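\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\ovl}{\overline}
\newcommand{\vp}{\varepsilon}
\newcommand{\ot}{\,\overline{\otimes}\,}
\newcommand{\M}{{\mathcal M}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Tr}{\operatorname{Tr}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\begin{center}
\LARGE PRIME FACTORS FROM ACTIONS OF\\
LATTICES IN SEMISIMPLE GROUPS
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\bigskip

\begin{abstract}
Let $\Gamma$ be a lattice in a connected semisimple Lie group $G$ with trivial center and no compact factors, and let
\[\M=L^\infty(X)\rtimes\Gamma\]
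be the type ${\rm II}_1$ factor of a free ergodic probability measure preserving action. We prove that $\M$ is prime whenever $\Gamma$ is irreducible, with no further condition on the rank of $G$ or on the action. For an arbitrary lattice, $\M$ is a tensor product of two type ${\rm II}_1$ factors if and only if the induced $G$--space is a product, and if and only if the orbit equivalence relation is a product. We also obtain unique prime factorization for tensor products of full factors arising from actions of irreducible lattices.
\end{abstract}

\section{Introduction}\label{sec1}

A type ${\rm II}_1$ factor is \emph{prime} if it is not the tensor product of two type ${\rm II}_1$ factors. This paper decides which of the group measure space factors $\M=L^\infty(X)\rtimes\Gamma$ are prime when $\Gamma$ is a lattice in a semisimple Lie group $G$. All actions of $\Gamma$ are free, ergodic and probability measure preserving. In 1983 Zimmer showed that, for simple $G$, the orbit equivalence relation of such an action is never a product of two infinite relations, \cite{Z1}. The corresponding statement for $\M$ is stronger, since a tensor decomposition of $\M$ need not respect the Cartan subalgebra $L^\infty(X)$.

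In real rank one the stronger statement is due to Ozawa, \cite{Oz1,Oz2}. Drimbe classified the tensor decompositions for actions of products of hyperbolic groups, \cite{Dr}, following the work of Drimbe, Hoff and Ioana on group factors of lattices in products of rank one groups, \cite{DHI}. When $G$ is simple of higher rank, the results known to us concern special actions, such as Bernoulli shifts, \cite{Po2}, and compact actions, \cite{IM}. The recent rigidity theorem of \cite{OA} for lattices with property (T) deals with twisted group factors, and does not cover crossed products by general actions.

We show in Theorem \ref{thm6.2} that $\M$ is prime for every action of every irreducible lattice. For example, this holds for all actions of ${\rm SL}_n(\bb Z)$ and of ${\rm SL}_n(\bb Z[\sqrt2])$, $n\ge2$. The result comes from a criterion which is valid for reducible lattices as well. Let
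\begin{equation}\label{eq1.1}
Z=\Gamma\backslash(G\times X)
\end{equation}
be the induced space, on which $G$ acts by right translation in the first variable. Theorem \ref{thm5.4} states that $\M$ fails to be prime exactly when there is a nontrivial decomposition $G=G'\times G''$ for which $Z$ is the product of a $G'$--space and a $G''$--space. In particular, $\M$ is prime if and only if the orbit equivalence relation is indecomposable.

The proof is a counting argument. A unitary $w=\sum w_\gamma u_\gamma$ in a crossed product by $\Gamma$ determines a probability measure
\begin{equation}\label{eq1.2}
\mu(w)=\sum_{\gamma\in\Gamma}\|w_\gamma\|_2^2\,\delta_\gamma
\end{equation}
on $G$. Along a sequence of such measures we count the simple roots which tend to infinity in the Cartan decomposition. This count cannot exceed the real rank $r$. Suppose that $G$ is simple and $\M=\cl P\ot\cl Q$. Exchanging the two copies of $\cl Q$ in $\M\ot\M$ produces a copy of $\Gamma$ which commutes with a diffuse subalgebra of $\M\otimes1$. That subalgebra makes one root diverge. After inducing from $\Gamma$ to $G$, and possibly interchanging $\cl P$ and $\cl Q$, a chain of centralizers in $G$ makes $r$ further roots diverge, which is one too many. For semisimple $G$ the same count divides the simple factors between $\cl P$ and $\cl Q$.

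Several ideas are borrowed. Passing from an amenable boundary action to an estimate in the minimal tensor norm is the method of Ozawa, \cite{Oz1}. Flag varieties were used as boundary pieces for higher rank lattices by Boutonnet, Ioana and Peterson, \cite{BIP}. Partial flips were applied to tensor decompositions by Isono and Marrakchi, \cite{IM}, and induction and comparison of ranks are familiar from Zimmer's work on cocycles, \cite{Z2}. We also need Christensen's averaging argument, \cite{Ch}, in the form given by Popa, Sinclair and Smith, \cite[Proposition 2.4]{PSS}.

Section \ref{sec2} collects background on tensor norms, induction and a compactification of $G$. The third section shows how to make one more root diverge, and the fourth carries out the count. In Section \ref{sec5} we convert the outcome into a splitting of $Z$. The last section treats irreducible lattices and unique factorization. The central estimate is Proposition \ref{pro3.2}, and a reader interested only in simple groups can stop at the end of Section \ref{sec3}.

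\section{Preliminaries}\label{sec2}

Throughout, $G=G_1\times\dots\times G_k$, where each $G_t$ is a connected noncompact simple Lie group with trivial center and real rank $r_t$. We put $r=\sum r_t$. A \emph{subproduct} $H$ is a product of some of the $G_t$, and $\gamma_H$ denotes the projection of $\gamma\in G$ to $H$. A \emph{simple subgroup} is a closed connected noncompact subgroup of some $G_t$ whose Lie algebra is simple. Such a group is linear, so it has finite center. By the Howe--Moore theorem, \cite{HM}, the coefficients of any of its continuous unitary representations without nonzero invariant vectors vanish at infinity. Consequently a vector fixed by a closed noncompact subgroup of $G_t$ is fixed by $G_t$.

Let $\Gamma$ be a lattice in $G$, acting freely and ergodically on a standard probability space $X$ and preserving the measure. We write $\cl A=L^\infty(X)$ and $\M=\cl A\rtimes\Gamma$, with canonical unitaries $u_\gamma$ and trace $\tau$. The nontrivial conjugacy classes of $\Gamma$ are infinite, by the Borel density theorem, so ergodicity gives
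\begin{equation}\label{eq2.1}
\{u_\gamma\colon\gamma\in\Gamma\}'\cap\M=\bb C1.
\end{equation}

Let $Y=G/\Gamma$ with its invariant probability measure, and let $\sigma\colon G\times Y\to\Gamma$ be the cocycle given by a Borel section. In $\M_Y=L^\infty(Y)\ot\M$ define unitaries $a_g$ by $a_g(y)=u_{\sigma(g,y)}$, and write $x\circ g$ for the function $y\mapsto x(gy)$. Then $a_{gh}=(a_g\circ h)a_h$, and $\|a_g-1\|_2\to0$ as $g\to e$. The formulas
\begin{equation}\label{eq2.2}
\alpha_g(x)=(a_gxa_g^*)\circ g^{-1},\qquad U_g^*\xi=(\xi\circ g)a_g
\end{equation}
define a trace preserving action of $G$ on $\M_Y$ and a continuous unitary representation on $L^2(\M_Y)$. They are induced from conjugation and from right multiplication by $\Gamma$, respectively. By (\ref{eq2.1}), only scalars are fixed by $\alpha$. For the left action of $\M_Y$ we have $U_g^*xU_g=x\circ g$, so $U_g$ commutes with $\M$.

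Two commuting unital $C^*$--algebras on a Hilbert space will be called \emph{min--independent} if the product map is contractive for the minimal tensor norm. We use the following known facts.

\begin{lem}\label{lem2.1}
\begin{itemize}
\item[\rm (i)] Min--independence of two von Neumann algebras passes to subalgebras, and to the restrictions to a common invariant subspace. If it holds on each member of a family of common invariant subspaces with dense span, then it holds on the whole space.
\item[\rm (ii)] An injective von Neumann algebra is min--independent of its commutant.
\item[\rm (iii)] If an exact $C^*$--algebra is min--independent of a $C^*$--algebra $\cl S$, then it is min--independent of $\cl S''$.
\end{itemize}
\end{lem}

Part (i) holds because a restriction map is the projection onto a direct summand, and because the direct sum of the restrictions to a spanning family is faithful. Part (ii) combines \cite{Co} and \cite{EL}. Part (iii) is property $C'$, \cite[Section 9.2]{BO}.

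Suppose that $\cl C_0$ is a weakly dense unital $C^*$--subalgebra of a von Neumann algebra $\cl C$, and that $\pi$ is a representation or anti--representation of $\cl C_0$. A vector is \emph{$\pi$--normal} if its functional on $\cl C_0$ has a normal extension to $\cl C$. These vectors form the range of a central projection of $\pi(\cl C_0)''$. On this range $\pi$ extends normally to $\cl C$, and we keep the same letter for the extension.

We next describe a compactification of Satake type, \cite{Sa}. Let $\Sigma$ be a set of simple restricted roots of $G$, so that $|\Sigma|=r$.

\begin{lem}\label{lem2.2}
There is a compact metrizable space $\ovl G=\ovl G_1\times\dots\times\ovl G_k$, with commuting continuous left and right actions of $G$, which has the following properties.
\begin{itemize}
\item[\rm (i)] The two sided orbits $O_I$ are indexed by the subsets $I\subseteq\Sigma$. We have $O_\emptyset=G$, and the closure of $O_I$ is $\bigcup_{J\supseteq I}O_J$.
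\item[\rm (ii)] For each orbit $O$ there are a closed subgroup $\Pi$ of $G$, a closed amenable normal subgroup $R$ of $\Pi$, a Borel section $s\colon G/\Pi\to G$, and Borel maps $\phi\colon O\to G/\Pi$ and $d\colon O\to D=\Pi/R$ such that
\begin{equation}\label{eq2.3}
\phi(gzh)=g\phi(z),\qquad d(gz)=\kappa(g,\phi(z))\,d(z)
\end{equation}
for $g,h\in G$ and $z\in O$, where $\kappa(g,x)=s(gx)^{-1}gs(x)R$. The map $d$ sends compact sets to relatively compact sets.
\end{itemize}
\end{lem}

\begin{proof}
Taking products, we may assume that $G$ is simple. Let $G=KAN$ be an Iwasawa decomposition, and let $G$ act on $E=\bigwedge^{\dim N}\mathfrak g$. The highest restricted weight $\chi$ is the sum of the positive roots, with multiplicities, and it is regular. Let $\ovl G$ be the closure of $G$ in the projective space of ${\rm End}(E)$.

For $I\subseteq\Sigma$, let $E_I$ be the sum of the weight spaces whose weights differ from $\chi$ by combinations of roots outside $I$. Let $p_I$ be the projection onto $E_I$ along the other weight spaces, and let $z_I$ be its projective class. Consider a sequence in the closed positive chamber of $A$ along which the roots in $I$ tend to infinity and the other simple roots converge. It converges in $\ovl G$ to a point of $Az_I$. By the Cartan decomposition, $\ovl G$ is therefore the union of the sets $O_I=Gz_IG$.

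Let $\Pi$ be the standard parabolic subgroup whose Levi subgroup has simple roots $\Sigma\setminus I$, and let $\Pi^-$ be its opposite. The reflection of $\chi$ in a simple root $\beta$ is a weight of $E_I$ exactly when $\beta\notin I$. It follows that $\Pi$ is the full stabilizer of $E_I$, and likewise $\Pi^-$ is the stabilizer of $\ker p_I$. Thus the $O_I$ are distinct. The projection $p_I$ commutes with the Levi subgroup, and is fixed on the left and right by the unipotent radicals of $\Pi$ and $\Pi^-$ respectively. Hence $\Pi z_I=z_I\Pi^-$. The Cartan decomposition of the Levi subgroup and the preceding limit computation now give the closure of $O_I$.

The group $R=\{g\colon gz_I=z_I\}$ consists of the elements which act on $E_I$ by scalars. It is normal in $\Pi$ and has finitely many components. Each $\beta\notin I$ is trivial on $R\cap A$, since $\chi$ and its reflection in $\beta$ are distinct weights of $E_I$. So $R$ contains no noncompact simple factor of the Levi subgroup, and is amenable.

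For $z=gz_Ih$ put $\phi(z)=g\Pi$ and $\phi'(z)=\Pi^-h$. Choose Borel sections $s$ of $G/\Pi$ and $s'$ of $\Pi^-\backslash G$ with values in $K$. There is a unique $d(z)\in\Pi/R$ with
\[z=s(\phi(z))\,d(z)z_I\,s'(\phi'(z)),\]
and (\ref{eq2.3}) follows. The set $\Pi z_I$ is a fiber of $(\phi,\phi')$, so it is closed in $O_I$ and homeomorphic to $\Pi/R$. If $C\subseteq O_I$ is compact, then $d(C)z_I$ lies in the compact set $KCK\cap\Pi z_I$.
\end{proof}

The \emph{depth} of $z\in O_I$ is $\dep(z)=|I|$. For a subproduct $H$, we let $\dep_H(z)$ be the number of roots of $H$ in $I$. The sets $\{\dep_H\ge j\}$ are closed and invariant, and $\dep_H\le\rk H$.

\begin{lem}\label{lem2.3}
There are simple subgroups $G_t=L^1\supseteq\dots\supseteq L^{r_t}$ and closed subgroups $T^i\cong\bb R$ of $L^i$ such that $T^i$ commutes with $L^j$ for $j>i$.
\end{lem}

\begin{proof}
Order the simple roots $\beta_1,\dots,\beta_{r_t}$ of $G_t$ so that each subdiagram $\{\beta_i,\dots,\beta_{r_t}\}$ is connected. Let $L^i$ be generated by the root subgroups for the roots in the span of this subdiagram. It is simple, of real rank $r_t-i+1$. Let $T^i$ be the one parameter subgroup of its split torus on which $\beta_{i+1},\dots,\beta_{r_t}$ are trivial.
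\end{proof}

\section{Increasing the depth}\label{sec3}

In this section and the next we fix a decomposition $\M=\cl P\ot\cl Q$ into type ${\rm II}_1$ factors. Our aim is to produce limits of the measures (\ref{eq1.2}) which live deep in the boundary of $\ovl G$. The first lemma attaches each simple subgroup to at least one of the two tensor factors. For a simple subgroup $L$ and for $\cl S\in\{\cl P,\cl Q\}$, let $\cl J(\cl S,L)$ be the von Neumann algebra on $L^2(\M_Y)$ generated by $\cl S$, $L^\infty(Y)$ and $\{U_l\colon l\in L\}$.

\begin{lem}\label{lem3.1}
Either $\cl P$ is not min--independent of $\cl J(\cl Q,L)$, or $\cl Q$ is not min--independent of $\cl J(\cl P,L)$.
\end{lem}

\begin{proof}
Choose a discrete free subgroup $\Phi\subseteq L$ of rank two, and let $\Phi_1$ consist of its two generators and their inverses. Let $\cl S$ be the $C^*$--algebra generated by $L^\infty(Y)$ and $U_\Phi$. Right multiplication by $\Gamma$ on $L^2(\M)$ is a multiple of the regular representation. Hence the pair $(L^\infty(Y),U)$ is a multiple of the natural covariant pair on $L^2(G)$. Since $\Phi$ has a fundamental domain in $G$, the algebra $\cl S$ is a quotient of the reduced crossed product of $L^\infty(Y)$ by $\Phi$, and so is exact.

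Suppose that both pairs in the statement are min--independent. Then the product map is contractive on $\cl P\otimes_{\min}(\cl Q\otimes_{\min}\cl S)$. By Lemma \ref{lem2.1} (iii), $\M$ and $\cl S$ are min--independent.

Choose $Y_0\subseteq Y$ of measure greater than $\sqrt3/2$ on which $\sigma(l,\cdot)$ takes finitely many values for each $l\in\Phi_1$. Consider the finite sum
\[x=\sum_{l\in\Phi_1}\sum_{\gamma\in\Gamma}u_\gamma\otimes U_l1_{Y_0\cap\{\sigma(l,\cdot)=\gamma\}}.\]
The product map sends $x$ to $\sum_lU_la_l1_{Y_0}$. Each unitary $U_la_l$ fixes the vector $1$, so this operator has norm at least $4\tau(1_{Y_0})>2\sqrt3$. On $L^2(\M)\otimes L^2(\M_Y)$, however, $x=\sum_lV_l1_{Y_0}$, where $V$ is induced from a multiple of the regular representation of $\Gamma$. The restriction of $V$ to $\Phi$ is a multiple of the regular representation, so $\|x\|_{\min}\le2\sqrt3$ by Kesten's formula. This is a contradiction.
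\end{proof}

We call $L\times\{e\}\subseteq G\times G$ \emph{active} if the first alternative of Lemma \ref{lem3.1} holds, and we call $\{e\}\times L$ \emph{active} if the second holds. This property passes to larger simple subgroups.

Let $\theta$ be the automorphism of $\M\ot\M$ which exchanges the two copies of $\cl Q$ and fixes both copies of $\cl P$. Put
\[\cl C=L^\infty(Y\times Y)\ot\M\ot\M,\qquad \cl D=L^\infty(Y\times Y)\ot1\ot\M,\]
and define unitaries in $\cl C$ by
\begin{equation}\label{eq3.1}
c_{(g,h)}(y,y')=\theta(a_g(y)\otimes a_h(y')),\qquad (g,h)\in G\times G.
\end{equation}
With $c$ in place of $a$, the formulas (\ref{eq2.2}) define an action $\alpha$ and a representation $U$ of $G\times G$. Again $\alpha$ fixes only scalars.

We regard $\cl C$ as the crossed product $\cl B\rtimes\Gamma$, where $\cl B=\cl D\ot\cl A$, and where $\cl A$ and the $u_\gamma$ are taken in the \emph{first} copy of $\M$. For a unitary $w\in\cl C$, the measure $\mu(w)$ of (\ref{eq1.2}) refers to this decomposition and is viewed on $\ovl G$. Limits of measures are weak$^*$ limits.

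\begin{pro}\label{pro3.2}
Let $L\subseteq G\times G$ be active. Let $b_n\in G\times G$ commute with $L$, and let $v_n\in\M\ot\M$ be unitaries which commute with $c_l$ for all $l\in L$. Suppose that $\mu(c_{b_n}v_n)\to\mu$. Fix a free ultrafilter $\omega$ and put
\[\mu_l=\lim_{n\to\omega}\mu(c_{lb_n}v_n),\qquad l\in L.\]
Then every limit point $\mu'$ of $\mu_l$, as $l\to\infty$ in $L$, satisfies
\begin{equation}\label{eq3.2}
\mu'(\dep\ge j+1)\ge\mu(\dep\ge j),\qquad j\ge0.
\end{equation}
\end{pro}

\begin{proof}
Fix an orbit $O$. Most of the proof is devoted to showing that
\begin{equation}\label{eq3.3}
\mu_l(O)=\mu(O),\qquad \lim_{l\to\infty}\mu_l(C)=0\quad\text{for compact }C\subseteq O.
\end{equation}

Let $\cl C_0$ be the $C^*$--algebra generated by $\cl B$ and the $u_\gamma$. On the Hilbert space ultrapower $\cl H=L^2(\cl C)^\omega$ define
\[\ell(x)(\xi_n)=((x\circ b_n)\xi_n),\quad \rho(x)(\xi_n)=(\xi_nx),\quad S_l(\xi_n)=(\xi_n\circ l^{-1})\]
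for $x\in\cl C_0$ and $l\in L$. Since $b_n$ commutes with $l$, conjugation by $S_l$ implements $x\mapsto x\circ l^{-1}$ in both $\ell$ and $\rho$.

A function $f\in C(\ovl G)$ acts on $L^2(\cl C)$ by $\sum\xi_\gamma u_\gamma\mapsto\sum f(\gamma)\xi_\gamma u_\gamma$, and hence acts on $\cl H$. Let $\mathsf e$ be the resulting spectral measure on $\ovl G$. It commutes with $\ell(\cl B)$, $\rho(\cl B)$ and $S_L$, while $\ell(u_\gamma)$ and $\rho(u_\gamma)$ implement left and right translation by $\gamma$. In particular, $\mathsf e(O)$ commutes with all of these operators.

Put $w=(c_{b_n}v_n)$ and $w^l=(c_{lb_n}v_n)$. These vectors are tracial, and so normal, for both $\ell$ and $\rho$. The scalar spectral measure of $w^l$ is $\mu_l$. Applying the cocycle identity to $lb_n=b_nl$ gives
\begin{equation}\label{eq3.4}
w^l=\ell(c_l)w=\rho(c_l)S_l^*w.
\end{equation}
Here the normal extensions act on these vectors by the same formulas as before, by the Kaplansky density theorem. The first equality in (\ref{eq3.4}) shows that $\|\mathsf e(O)w^l\|=\|\mathsf e(O)w\|$, which is the first part of (\ref{eq3.3}).

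We now twist the left action, using the notation of Lemma \ref{lem2.2} (ii). Let $\lambda$ be the left regular representation of $D$. On $\cl K=\mathsf e(O)\cl H\otimes L^2(D)$ put
\[W=\int_O d\mathsf e(z)\otimes\lambda(d(z)),\qquad \pi(x)=W(\ell(x)\otimes1)W^*,\]
and let $\rho$ and $S$ act on the first leg. Then $W$ commutes with $S_L$, and $\pi=\ell\otimes1$ on $\cl B$. By (\ref{eq2.3}),
\begin{equation}\label{eq3.5}
\pi(u_\gamma)=(\ell(u_\gamma)\otimes1)\int_O d\mathsf e(z)\otimes\lambda\big(\kappa(\gamma,\phi(z))\big).
\end{equation}
The integrand depends only on $\phi(z)$, which is invariant under right translation. Thus $\pi$ commutes with $\rho$.

Let $f\in C_0(G/R)$ act on $\cl K$ as the function $(z,d')\mapsto f(s(\phi(z))d')$ on $O\times D$. This representation is nondegenerate and commutes with $\pi(\cl B)$, $\rho(\cl C_0)$ and $S_L$. It is covariant for the unitaries (\ref{eq3.5}), because
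\[s(\gamma x)\kappa(\gamma,x)d'=\gamma s(x)d'.\]
We obtain a representation of $(\cl A\otimes C_0(G/R))\rtimes\Gamma$. This $C^*$--algebra is Morita equivalent to a crossed product of an abelian $C^*$--algebra by the amenable group $R$, \cite{Ri}, so it is nuclear. It therefore generates an injective von Neumann algebra, which contains $\pi(\cl A)$ and the $\pi(u_\gamma)$. By Lemma \ref{lem2.1} (ii), the algebras
\begin{equation}\label{eq3.6}
\big(\pi(\cl A)\cup\{\pi(u_\gamma)\}_{\gamma\in\Gamma}\big)''\quad\text{and}\quad\big(\pi(\cl D)\cup\rho(\cl C_0)\cup S_L\big)''
\end{equation}
are min--independent.

Let $p$ and $q$ be the projections onto the $\pi$--normal and the $\rho$--normal vectors of $\cl K$. They commute with each other and with $\pi$, $\rho$ and $S$. On $q\cl K$ put $\tilde U_l=S_l\rho(c_l^*)$, and on $\cl K_0=pq\cl K$ put
\[V_l=\tilde U_l\pi(c_l).\]
We have $\tilde U_l^*\pi(x)\tilde U_l=\pi(x\circ l)$ on $\cl K_0$ for all $x\in\cl C$. It follows from the cocycle identity that $V$ is a unitary representation of $L$, and that $V_l\pi(x)V_l^*=\pi(\alpha_l(x))$.

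Take $0\le\eta\in C_c(D)$, and put $\zeta'=\mathsf e(O)w\otimes\eta$ and $\zeta=W\zeta'$. Then $p\zeta=\zeta$ and $q\zeta'=\zeta'$, so $q\zeta$ and $p\zeta'$ lie in $\cl K_0$. By (\ref{eq3.4}), $\|S_lw-w\|\le2\|c_l-1\|_2$. Also $\pi(c_l)$ and $\rho(c_l^*)$ tend strongly to $1$ on $\cl K_0$ as $l\to e$. Hence $q\zeta$ and $p\zeta'$ generate a continuous subrepresentation of $V$. Using (\ref{eq3.4}) again,
\begin{align}
\langle V_lq\zeta,p\zeta'\rangle&=\langle\pi(c_l)\zeta,\tilde U_l^*\zeta'\rangle
=\langle W(\mathsf e(O)w^l\otimes\eta),\mathsf e(O)w^l\otimes\eta\rangle\nonumber\\
\label{eq3.7}
&=\int_O\langle\lambda(d(z))\eta,\eta\rangle\,d\mu_l(z).
\end{align}
The integrand is nonnegative. Given a compact $C\subseteq O$, we can choose $\eta$ so that it is at least $1$ on $C$. By the Howe--Moore theorem, (\ref{eq3.3}) will follow once we know that $V$ has no nonzero invariant vector.

Suppose that $\xi\in\cl K_0$ is such a vector. By symmetry we may assume that $L\subseteq G_t\times\{e\}$. Identify $\M_Y$ with $L^\infty(Y)\ot\theta(\M\otimes1)\subseteq\cl C$, using the first variable of $Y\times Y$. Then $c_l=a_l$, the algebra $\cl P$ lies in the first copy of $\M$, and $\cl Q$ and $L^\infty(Y)$ lie in $\cl D$. The functional of $\xi$ on $\M_Y$ has an $\alpha(L)$--invariant density $h$, with support $f\ne0$. The map $\pi(x)\xi\mapsto xh^{1/2}$ identifies the closure of $\pi(\M_Y)\xi$ with $L^2(\M_Y)f$. It carries $\tilde U_l$ to $U_l$, because
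\[\tilde U_l^*\pi(x)\xi=\pi((x\circ l)a_l)\xi,\qquad U_l^*(xh^{1/2})=(x\circ l)a_lh^{1/2}.\]
Restrict the algebras (\ref{eq3.6}) to $\cl K_0$, pass to subalgebras, and restrict again. Lemma \ref{lem2.1} (i) shows that $\cl P$ and $\cl J(\cl Q,L)$ are min--independent on $L^2(\M_Y)f$.

If $g$ lies in the product of the simple factors of $G$ other than $G_t$, then $U_g$ commutes with $\cl P$ and normalizes $\cl J(\cl Q,L)$. So the two algebras are also min--independent on $U_g(L^2(\M_Y)f)=L^2(\M_Y)\alpha_g(f)$. The projection $f$ is fixed by $L$, and hence by $G_t$. The supremum of these $\alpha_g(f)$ is therefore $G$--invariant, and equals $1$. Thus $\cl P$ and $\cl J(\cl Q,L)$ are min--independent on $L^2(\M_Y)$. This contradicts the assumption that $L$ is active, and (\ref{eq3.3}) is proved.

Finally, let $\mu_{l_i}\to\mu'$ with $l_i\to\infty$, and let $N$ be the compact set $\{\dep\ge j\}$. After passing to a subsequence, the restrictions of $\mu_{l_i}$ to $N$ converge to a measure $\nu\le\mu'$. By (\ref{eq3.3}), $\nu$ has mass $\mu(N)$. Each orbit of depth $j$ is open in $N$, so (\ref{eq3.3}) also shows that it is $\nu$--null. This gives (\ref{eq3.2}).
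\end{proof}

For each $t$, use Lemma \ref{lem3.1} to choose $F_t$ among $G_t\times\{e\}$ and $\{e\}\times G_t$ so that its copy of the smallest group in Lemma \ref{lem2.3} is active. Then the whole chain in $F_t$ is active. For $J\subseteq\{1,\dots,k\}$ put $F_J=\prod_{t\in J}F_t$ and $m=\rk F_J$. Listing the chains of the factors one after another, in any order of the factors, gives active groups $L^1,\dots,L^m$ and subgroups $T^i\subseteq L^i$ such that $T^i$ commutes with $L^j$ for $j>i$.

\begin{cor}\label{cor3.3}
Let $\cl V$ be a set of unitaries in $\M\ot\M$ which commute with $c_g$ for all $g\in F_J$, and let $0\le i\le m$. Suppose that $\mu$ lies in the closure of
\[\{\mu(c_bv)\colon b\in T^1\cdots T^i,\ v\in\cl V\}.\]
Then the closure of $\{\mu(c_bv)\colon b\in F_J,\ v\in\cl V\}$ contains a measure $\mu'$ with
\begin{equation}\label{eq3.8}
\mu'(\dep\ge j+m-i)\ge\mu(\dep\ge j),\qquad j\ge0.
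\end{equation}
\end{cor}

\begin{proof}
If $i<m$, apply Proposition \ref{pro3.2} to $L^{i+1}$ and let $l\to\infty$ in $T^{i+1}$. This gains one in depth and restores the hypothesis with $i+1$ in place of $i$. Repeat until $i=m$.
\end{proof}

This already settles the case of a simple group $G$. Suppose, for instance, that $F_1=G\times\{e\}$, and take unitaries $v_n\in\cl Q\otimes1$ tending weakly to $0$. Since $\cl Q$ has no type I corner, we may also require that $\|(v_n)_\gamma\|_2\to0$ for each $\gamma$, by Popa's intertwining theorem, \cite[Section 2]{Po1}. Every limit of $\mu(v_n)$ then has depth at least $1$ almost everywhere. Corollary \ref{cor3.3} produces points of depth $r+1$, which do not exist.

\section{Tightness in the simple factors}\label{sec4}

When $k>1$ we must record the simple factors in which the depth is gained. Let $H$ be a subproduct. A set of unitaries $w\in\cl C$ is \emph{tight in $H$} if the images of the measures $\mu(w)$ in $H$ form a tight family. Equivalently, every limit of these measures has $\dep_H=0$ almost everywhere. A sequence \emph{escapes in $H$} if the mass of each compact subset of $H$ tends to $0$, so that every limit has $\dep_H\ge1$ almost everywhere.

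We write $\lambda$ for the left regular representation of $H$. The formula
\[\Delta(bu_\gamma)=bu_\gamma\otimes\lambda(\gamma_H),\qquad b\in\cl B,\ \gamma\in\Gamma,\]
defines a normal representation of $\cl C$ on $L^2(\cl C)\otimes L^2(H)$.

\begin{lem}\label{lem4.1}
Let $F$ be a simple factor of $G\times G$. Either $\{c_g\colon g\in F\}$ is tight in $H$, or $c_g$ escapes in $H$ as $g\to\infty$ in $F$.
\end{lem}

\begin{proof}
The unitaries $V_g=(U_g\otimes1)\Delta(c_g)$ form a continuous representation of $G\times G$. For compact $C\subseteq H$ let $e_C=1\otimes1_C$, which commutes with $U_g\otimes1$. Let $\cl X$ be the closed subspace of vectors $\xi$ such that
\[\sup_{g\in F}\|(1-e_C)V_g\xi\|=\sup_{g\in F}\|(1-e_C)\Delta(c_g)\xi\|\longrightarrow0\]
as $C$ increases to $H$. The algebras $\Delta(\cl C)$ and $L^\infty(H)$ generate the crossed product $(\cl B\ot L^\infty(H))\rtimes\Gamma$. The space $\cl X$ is invariant under its commutant and under right translation by $H$. So the projection onto $\cl X$ lies in this crossed product and has Fourier coefficients in $\cl B$. It thus equals $\Delta(f)$ for a projection $f\in\cl C$.

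Clearly $\cl X$ is invariant under $V_F$. Let $h\in G\times G$ commute with $F$, and let $\xi\in\cl X$. Then
\[V_gV_h\xi=(U_h\otimes1)\Delta(c_h)V_g\xi,\qquad g\in F.\]
The functionals of the vectors $V_g\xi$ on $\cl C$ are translates of one normal functional by trace preserving automorphisms, so their densities are uniformly integrable. Choose contractions $x_n$ with finite Fourier support and $\|x_n-c_h\|_2\to0$. Then $\Delta(x_n)V_g\xi\to\Delta(c_h)V_g\xi$ uniformly in $g$. Each $\Delta(x_n)$ maps the range of $e_C$ into the range of some $e_{C'}$, and so $V_h\xi\in\cl X$. Hence $f$ is $\alpha$--invariant, and equals $0$ or $1$.

Let $0\le\eta\in C_c(H)$ be nonzero. If $f=1$, then $1\otimes\eta\in\cl X$, which gives tightness. If $f=0$, then $V|_F$ has no nonzero invariant vector, and
\[\langle V_g(1\otimes\eta),1\otimes\eta\rangle=\int\langle\lambda(\gamma_H)\eta,\eta\rangle\,d\mu(c_g)(\gamma)\]
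tends to $0$ as $g\to\infty$ in $F$. Since $\eta$ is arbitrary, $c_g$ escapes.
\end{proof}

\begin{lem}\label{lem4.2}
Let $v_n,w_n\in\cl C$ be unitaries such that $\{v_n\}$ is tight in $H$, $\mu(w_n)\to\mu$ and $\mu(v_nw_n)\to\mu'$. If $\mu(\dep_H>j)=0$, then $\mu'(\dep_H>j)=0$.
\end{lem}

\begin{proof}
We push all measures forward to $\ovl H$, and put $N=\{\dep_H>j\}$. Fix $\vp>0$. Choose a compactly supported coefficient $\psi=\langle\lambda(\cdot)\eta,\eta'\rangle$, with $0\le\psi\le1$, which equals $1$ on a set of $\mu(v_n)$--measure at least $1-\vp^2$ for all $n$. Let $C$ be its support. Multiplying the Fourier coefficients of $v_n$ by $\psi(\gamma_H)$ gives a slice $v_n'$ of $\Delta(v_n)$, with
\[\|v_n'\|\le\|\eta\|\,\|\eta'\|,\qquad\|v_n-v_n'\|_2\le\vp.\]
For $E\subseteq\ovl H$, the Fourier coefficients of $v_n'w_n$ in $E$ depend only on those of $w_n$ in $C^{-1}E$. Hence
\begin{equation}\label{eq4.1}
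\mu(v_nw_n)(E)^{1/2}\le\vp+\|\eta\|\,\|\eta'\|\,\mu(w_n)(C^{-1}E)^{1/2}.
\end{equation}
If $E$ is a closed neighborhood of $N$, then letting $n\to\infty$ gives
\[\mu'(N)^{1/2}\le\vp+\|\eta\|\,\|\eta'\|\,\mu(C^{-1}E)^{1/2}.\]
As $E$ decreases to the closed invariant set $N$, so does $C^{-1}E$. Thus $\mu'(N)\le\vp^2$.
\end{proof}

We can now divide the simple factors of $G$ between $\cl P$ and $\cl Q$. A unitary $v\in\M$ is identified with $v\otimes1\in\cl C$.

\begin{thm}\label{thm4.3}
There are complementary subproducts $G'$ and $G''$ such that no sequence of unitaries in $\cl Q$ escapes in $G'$, and no sequence of unitaries in $\cl P$ escapes in $G''$.
\end{thm}

\begin{proof}
Say that $F_s$ \emph{reaches} $t$ if the second alternative of Lemma \ref{lem4.1} holds for $F=F_s$ and $H=G_t$. Suppose that $F_s$ reaches two indices. List the chains of all $k$ factors, beginning with that of $F_s$. Any limit of $\mu(c_b)$, as $b\to\infty$ in $T^1$, has depth at least $2$ almost everywhere. Corollary \ref{cor3.3}, with $i=1$ and $\cl V=\{1\}$, then produces points of depth $r+1$. So each $F_s$ reaches at most one index.

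For $J\subseteq\{1,\dots,k\}$, let $H_J$ be the product of those $G_t$ for which $t$ is reached by some $F_s$ with $s\in J$. Let $H_J^c$ be the complementary subproduct. We have $c_{gh}=(c_g\circ h)c_h$ and $\mu(c_g\circ h)=\mu(c_g)$. Lemma \ref{lem4.2}, with $j=0$, therefore shows that
\begin{equation}\label{eq4.2}
\{c_g\colon g\in F_J\}\text{ is tight in }H_J^c.
\end{equation}
On the other hand, Corollary \ref{cor3.3} with $i=0$ and $\cl V=\{1\}$ gives a limit of the measures $\mu(c_g)$, $g\in F_J$, which has depth at least $\rk F_J$ almost everywhere. Thus
\begin{equation}\label{eq4.3}
\rk F_J\le\rk H_J.
\end{equation}
Taking $J=\{1,\dots,k\}$, we see that every index is reached. So each $F_s$ reaches exactly one index $t(s)$, and $s\mapsto t(s)$ is a bijection. Taking $J=\{s\}$ gives $r_s\le r_{t(s)}$ for all $s$, and summing shows that these are equalities. Hence equality always holds in (\ref{eq4.3}).

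Now let $J=\{s\colon F_s\subseteq G\times\{e\}\}$, and put $G'=H_J$ and $G''=H_J^c$. For $g\in F_J$, the values of $c_g$ lie in $\theta(\M\otimes1)$, which commutes with $\cl Q\otimes1$. Suppose that unitaries $v_n\in\cl Q$ escape in $G'$. We may assume that $\mu(v_n)\to\mu$. Let $j$ be the largest value which $\dep_{G''}$ takes on a set of positive $\mu$--measure. Then $\mu(\dep\ge j+1)>0$. Corollary \ref{cor3.3} gives a limit $\mu'$ of measures $\mu(c_{g_i}v_{n_i})$, with $g_i\in F_J$, such that
\begin{equation}\label{eq4.4}
\mu'(\dep\ge j+1+\rk G')>0.
\end{equation}
Along a subsequence, $\mu(v_{n_i})$ converges either to $\mu$ or to one of the measures $\mu(v_n)$. In both cases (\ref{eq4.2}) and Lemma \ref{lem4.2} give $\mu'(\dep_{G''}>j)=0$. Since $\dep_{G'}\le\rk G'$, this contradicts (\ref{eq4.4}).

The assertion about $\cl P$ follows in the same way from the complement of $J$, because $\theta(1\otimes\M)$ commutes with $\cl P\otimes1$.
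\end{proof}

\section{Splitting the induced action}\label{sec5}

This section turns Theorem \ref{thm4.3} into a statement about bimodules, and then recovers the space $Z$ of (\ref{eq1.1}) from their endomorphisms. For a subproduct $H$, let $\Gamma$ act on $H\times X$ by $\gamma(g,x)=(\gamma_Hg,\gamma x)$, and put
\[\cl N_H=L^\infty(H\times X)\rtimes\Gamma,\qquad\cl H_H=L^2(\cl N_H,\Tr),\]
where $\Tr$ is the semifinite trace given by Haar measure. Right translation defines a trace preserving action of $H$ on $\cl N_H$, whose fixed point algebra is $\M$. We regard $\cl H_H$ as an $\M$--bimodule. Since the action on $X$ is free, its space of $\cl A$--central vectors is $L^2(H\times X)$.

We will use a theorem of Bader, Duchesne and L\'ecureux, \cite{BDL}. It states that a conjugation invariant probability measure on the closed amenable subgroups of a locally compact second countable group is carried by the subgroups of the amenable radical. For $H$, this radical is trivial.

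\begin{lem}\label{lem5.1}
Let $\M=\cl P\ot\cl Q$, and suppose that no sequence of unitaries in $\cl Q$ escapes in $H$. Then $H\ne G$, and there is a $\cl P$--bimodule $\cl K$ such that $\cl H_H\cong\cl K\otimes L^2(\cl Q)$ as $\M$--bimodules.
\end{lem}

\begin{proof}
By hypothesis there are $\vp>0$ and a compact $C\subseteq H$ such that
\[\mu(v)(\{\gamma\colon\gamma_H\in C\})\ge\vp\]
for all unitaries $v\in\cl Q$. Choose $0\le\eta\in C_c(H)\subseteq\cl N_H$ with $\langle\lambda(g)\eta,\eta\rangle\ge1$ on $C$. Then
\begin{equation}\label{eq5.1}
\Tr(v\eta v^*\eta)=\int\langle\lambda(\gamma_H)\eta,\eta\rangle\,d\mu(v)(\gamma)\ge\vp.
\end{equation}
As in \cite{Ch} and \cite[Proposition 2.4]{PSS}, let $h$ be the element of least $2$--norm in the closed convex hull of the operators $v\eta v^*$. It is positive, bounded and square integrable, and it commutes with $\cl Q$ by uniqueness. By (\ref{eq5.1}), $h\ne0$. A suitable spectral projection $e$ of $h$ is nonzero and has finite trace, so the finite algebra $e\cl N_He$ contains the type ${\rm II}_1$ factor $\cl Qe$. Since $\cl N_G\cong L^\infty(Z)\ot B(\ell^2\Gamma)$ is of type I, we conclude that $H\ne G$.

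Let $\cl N_0=\cl Q'\cap\cl N_H$, and let $\cl N_1$ be generated by $\cl N_0$ and $\cl Q$. Then $\cl N_1$ contains $\M$ and is invariant under right translation. We claim that $\cl N_1=\cl N_H$.

Averaging $h$ over the unitaries of $\cl A$ shows that its expectation $f$ onto $L^\infty(H\times X)$ belongs to $\cl N_1$. This function is nonzero and square integrable. Put $f_\gamma=u_\gamma fu_\gamma^*$ and
\[\xi(x)=(f_\gamma(\cdot,x))_{\gamma\in\Gamma}\in L^2(H)^\Gamma,\qquad x\in X.\]
By ergodicity, $\xi(x)\ne0$ almost everywhere, so its stabilizer $K_x$ under left translation is compact. We have $K_{\gamma x}=\gamma_HK_x\gamma_H^{-1}$. The distribution of $K_x$ is thus $\Gamma$--invariant, and averaging its translates over $G/\Gamma$ gives an $H$--invariant probability measure on compact subgroups of $H$. By \cite{BDL}, $K_x$ is trivial almost everywhere. It follows that the functions
\[(g,x)\mapsto\int_Hf_\gamma(gg',x)\psi(g')\,dg',\]
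for $\gamma\in\Gamma$ and $\psi$ in a countable $L^2$--dense subset of $C_c(H)$, separate the points of $H\times\{x\}$ for almost every $x$. They belong to $\cl N_1$, and together with $\cl A$ they generate $L^\infty(H\times X)$. This proves the claim.

The square integrable elements of $\cl N_0$ form a nonzero ideal $\mathfrak n$. Its support is central in $\cl N_0$ and invariant under right translation. So it lies in $\M$ and commutes with $\cl P$ and $\cl Q$, and hence equals $1$. The span of $\cl Q\mathfrak n$ is therefore a weakly dense $*$--subalgebra of $\cl N_H$ consisting of square integrable elements, and so is dense in $\cl H_H$.

Let $\cl K$ be the space of $\cl Q$--central vectors in $\cl H_H$. It is a $\cl P$--bimodule containing $\mathfrak n$. Uniqueness of the trace on $\cl Q$ gives $\langle x\zeta,\zeta'\rangle=\tau(x)\langle\zeta,\zeta'\rangle$ for $x\in\cl Q$ and $\zeta,\zeta'\in\cl K$. Hence $\zeta\otimes x\mapsto x\zeta$ is the required unitary.
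\end{proof}

Let $\cl Z_H=L^\infty(H\times X)^\Gamma$. Then $\cl Z_G=L^\infty(Z)$, and $\cl Z_H$ is the subalgebra of $L^\infty(Z)$ fixed by the subproduct complementary to $H$.

\begin{lem}\label{lem5.2}
Restriction to $L^2(H\times X)$ identifies the algebra $\cl E_H$ of $\M$--bimodule endomorphisms of $\cl H_H$ with the crossed product $\cl Z_H\rtimes H$, generated by multiplication operators and right translations.
\end{lem}

\begin{proof}
An endomorphism preserves the $\cl A$--central vectors and is determined by its restriction to them. This restriction commutes with $\cl A$ and with the action of $\Gamma$. Conversely, an operator $T$ with these two properties defines the endomorphism $\sum\xi_\gamma u_\gamma\mapsto\sum(T\xi_\gamma)u_\gamma$. So $\cl E_H$ is the algebra of $\Gamma$--fixed points in
\[B(L^2H)\ot\cl A=L^\infty(H\times X)\rtimes H.\]
Here $\Gamma$ fixes the right translations. Realize this crossed product as the algebra of $H$--fixed points in $L^\infty(H\times X)\ot B(L^2H)$, \cite[Chapter X]{Ta}. In this picture $\Gamma$ acts on the first leg only, so its fixed point algebra is $\cl Z_H\rtimes H$.
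\end{proof}

We say that $Z$ \emph{splits along} $G=G'\times G''$ if it is isomorphic, as a measured $G$--space, to the product of a probability measure preserving $G'$--space $Z'$ and a probability measure preserving $G''$--space $Z''$.

\begin{pro}\label{pro5.3}
The subproducts $G'$ and $G''$ of Theorem \ref{thm4.3} are nontrivial, and $Z$ splits along $G'\times G''$.
\end{pro}

\begin{proof}
By Lemma \ref{lem5.1} and its counterpart for $\cl P$, neither subproduct equals $G$, and
\[\cl H_{G'}\cong\cl K'\otimes L^2(\cl Q),\qquad\cl H_{G''}\cong L^2(\cl P)\otimes\cl K''\]
for a $\cl P$--bimodule $\cl K'$ and a $\cl Q$--bimodule $\cl K''$. Now $\cl H_H$ is the bimodule associated with the representation of $\Gamma$ on $L^2(H)$, and fusion of such bimodules corresponds to the tensor product of representations. Therefore
\begin{equation}\label{eq5.2}
\cl H_G\cong\cl H_{G'}\otimes_\M\cl H_{G''}\cong\cl K'\otimes\cl K''.
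\end{equation}
By the commutation theorem for tensor products, the endomorphism algebra of $\cl K'\otimes\cl K''$ is generated by the $\cl P$--bimodule endomorphisms of $\cl K'$ and the $\cl Q$--bimodule endomorphisms of $\cl K''$. Thus $\cl E_G$ is generated by $\cl E_{G'}\otimes_\M1$ and $1\otimes_\M\cl E_{G''}$. On $L^2(G\times X)$ these are the natural copies of $\cl Z_{G'}\rtimes G'$ and $\cl Z_{G''}\rtimes G''$. Lemma \ref{lem5.2} gives
\[(\cl Z_{G'}\vee\cl Z_{G''})\rtimes G=L^\infty(Z)\rtimes G.\]
The conditional expectation of $L^\infty(Z)$ onto $\cl Z_{G'}\vee\cl Z_{G''}$ is equivariant, so it extends to a normal expectation between these crossed products. This extension must be the identity. Hence $\cl Z_{G'}$ and $\cl Z_{G''}$ generate $L^\infty(Z)$.

Finally, the expectation of a $G''$--invariant function onto the $G'$--invariant functions is $G$--invariant, and so is constant. The two subalgebras are therefore independent, which gives the splitting.
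\end{proof}

The results so far combine to give the following criterion.

\begin{thm}\label{thm5.4}
Let $\Gamma$ be a lattice in a connected semisimple Lie group $G$ with trivial center and no compact factors. For a free ergodic probability measure preserving action of $\Gamma$ on $X$, the following are equivalent:
\begin{itemize}
\item[\rm (i)] $L^\infty(X)\rtimes\Gamma$ is not prime;
\item[\rm (ii)] the induced space $Z$ splits along a decomposition $G=G'\times G''$ into nontrivial subproducts;
\item[\rm (iii)] the orbit equivalence relation is isomorphic to a product of two ergodic probability measure preserving relations with infinite classes.
\end{itemize}
\end{thm}

\begin{proof}
Proposition \ref{pro5.3} shows that (i) implies (ii), and (iii) clearly implies (i). Assume (ii). The action of $G$ on $Z$ is free and ergodic, so the same is true of $G'$ on $Z'$ and of $G''$ on $Z''$. Their cross section relations are ergodic, preserve a probability measure and have infinite classes. The product of these two relations is a cross section relation for $Z$, and so is the orbit relation of $\Gamma$ on $X$. Any two cross section relations are stably isomorphic; for these facts see \cite[Section 4]{KPV}. Absorbing the amplification into one factor gives (iii).
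\end{proof}

\section{Irreducible lattices}\label{sec6}

A lattice is \emph{irreducible} if it projects densely to every proper subproduct. This is automatic when the ambient group is simple. We first show that a splitting of $Z$ cannot cut across an irreducible lattice.

\begin{lem}\label{lem6.1}
Suppose that $Z$ splits along $G'\times G''$. Let $\Lambda$ be an irreducible lattice in a subproduct $H$, and suppose that $\Lambda\backslash H$ is a quotient of the $G$--space $Z$. Then $H\subseteq G'$ or $H\subseteq G''$.
\end{lem}

\begin{proof}
Suppose that $H\cap G'$ and $H\cap G''$ are both nontrivial. Every simple factor of $H$ acts ergodically on $\Lambda\backslash H$, by irreducibility. Choose a simple factor of $H\cap G''$, and an element $g$ of it whose powers tend to infinity. Let $f$ be a bounded function on $\Lambda\backslash H$ with mean zero and $\|f\|_2=1$. By the Howe--Moore theorem, $\langle f\circ g^n,f\rangle\to0$.

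Regard $f$ as a function on $Z'\times Z''$, and put $f_z=f(\cdot,z)\in L^2(Z')$ for $z\in Z''$. Integration over $Z'$ is the projection onto the $G'$--invariant functions. It sends functions on $\Lambda\backslash H$ to constants, since $G'$ is ergodic there. Hence, for almost every $z$,
\begin{equation}\label{eq6.1}
\|f_z\|_2=1,\qquad\langle f_{g^nz},f_z\rangle=\langle f\circ g^n,f\rangle\longrightarrow0.
\end{equation}
But $L^2(Z')$ is separable, so Poincar\'e recurrence on $Z''$ shows that $f_z$ is a limit point of $(f_{g^nz})_{n\ge1}$ for almost every $z$. This contradicts (\ref{eq6.1}).
\end{proof}

In the main theorem we allow a finite center. Irreducibility then refers to the image of the lattice in the adjoint group.

\begin{thm}\label{thm6.2}
Let $\Gamma$ be an irreducible lattice in a nontrivial connected semisimple Lie group with finite center and no compact factors. Then $L^\infty(X)\rtimes\Gamma$ is prime for every free ergodic probability measure preserving action of $\Gamma$ on $X$.
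\end{thm}

\begin{proof}
If the center is trivial, apply Lemma \ref{lem6.1} to the quotient $\Gamma\backslash G$ of $Z$, and then use Theorem \ref{thm5.4}. In general, let $C$ be the intersection of $\Gamma$ with the center. Then $\Gamma/C$ is an irreducible lattice in the adjoint group, and it acts freely and ergodically on $X/C$. The orbit relation of this action is the restriction of that of $\Gamma$ to a fundamental domain for $C$. So the two factors are amplifications of each other, and amplification preserves primeness.
\end{proof}

\begin{cor}\label{cor6.3}
The factor $L(\bb Z^n\rtimes{\rm SL}_n(\bb Z))$ is prime for every $n\ge2$.
\end{cor}

\begin{proof}
It is the crossed product for the action of ${\rm SL}_n(\bb Z)$ on the $n$--torus, which is free and ergodic.
\end{proof}

For full factors the same method locates the tensor factors up to unitary conjugacy. Fullness is automatic when the lattice has property (T), by (\ref{eq2.1}). We use it through a spectral gap argument of the kind developed in \cite{IM}. The symbol $\prec$ refers to Popa's intertwining relation, \cite{Po1}.

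\begin{thm}\label{thm6.4}
For $1\le i\le n$, let $\Gamma_i$ be an irreducible lattice in a nontrivial connected semisimple Lie group $G^{(i)}$ with trivial center and no compact factors. Let $\M_i=L^\infty(X_i)\rtimes\Gamma_i$ arise from a free ergodic probability measure preserving action, and suppose that each $\M_i$ is full. Write $\M_I$ for the tensor product of the $\M_i$ with $i\in I$. If
\[\M_1\ot\cdots\ot\M_n=\cl P\ot\cl Q\]
for type ${\rm II}_1$ factors $\cl P$ and $\cl Q$, then there are a nonempty proper subset $I$, a number $t>0$ and a unitary $u$ such that
\begin{equation}\label{eq6.2}
u\cl Pu^*=\M_I^t,\qquad u\cl Qu^*=\M_{I^c}^{1/t}.
\end{equation}
\end{thm}

\begin{proof}
Apply the previous sections to the product action of $\Gamma=\prod\Gamma_i$, whose crossed product is $\M=\M_1\ot\cdots\ot\M_n$. By Proposition \ref{pro5.3} and Lemma \ref{lem6.1}, $G'=\prod_{i\in I}G^{(i)}$ for a nonempty proper subset $I$. Put $\cl A_I=L^\infty(\prod_{i\in I}X_i)$. Then $\cl H_{G'}$ is a multiple of the first of the three bimodules
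\begin{equation}\label{eq6.3}
L^2(\M)\otimes_{\cl A_I\ot\M_{I^c}}L^2(\M),\qquad L^2(\M)\otimes_{\M_{I^c}}L^2(\M),\qquad L^2(\M).
\end{equation}
The first is weakly contained in the second because $\cl A_I$ is abelian. The second is weakly contained in the third because $\M_I$ is a factor.

By \cite{Co}, $\M$ and hence $\cl Q$ are full. There are therefore unitaries $v_1,\dots,v_m\in\cl Q$ such that $0$ is isolated in the spectrum of
\[T=\sum_j|v_j-v_j^{\rm op}|^2\]
on $L^2(\M)$, and such that the kernel of $T$ consists of the $\cl Q$--central vectors. The kernel projection $e$ belongs to the $C^*$--algebra generated by the left and right actions of $\M$, and satisfies $(v-v^{\rm op})e=0$ for all $v\in\cl Q$. By weak containment, $e$ acts in each of the bimodules (\ref{eq6.3}) as the projection onto the $\cl Q$--central vectors. It is nonzero in the first, by Lemma \ref{lem5.1}, and so it is nonzero in the second. Thus $\cl Q\prec\M_{I^c}$, and in the same way $\cl P\prec\M_I$.

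Since $\cl P$ has factorial relative commutant, \cite[Proposition 12]{OP} gives a decomposition $\M=\M_I^t\ot\M_{I^c}^{1/t}$ and a unitary $u$ with $u\cl Pu^*\subseteq\M_I^t$. Then
\[\M_I^t=u\cl Pu^*\ot\cl P_0,\qquad u\cl Qu^*=\cl P_0\ot\M_{I^c}^{1/t}\]
for a factor $\cl P_0$. The relation $\cl Q\prec\M_{I^c}$ forces $\cl P_0$ to be finite dimensional, and changing $t$ gives (\ref{eq6.2}).
\end{proof}

\end{document}
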